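# Kolmogorov Tori in the Planetary Problem, Uniformly in the Number of Planets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatial planetary problem has a positive measure set of quasi-periodic motions under conditions on the masses and the semi-major axes that do not depend on the number of planets. The masses may be equal and the axes may grow in a fixed geometric progression. Eccentricities close to 1 and large inclinations are allowed. The proof rests on a multi-scale KAM theorem in which no Diophantine condition is imposed. Resonant harmonics are kept, and the frequencies are chosen at random, scale by scale, so that the total weight of these harmonics contracts.

## 1. Background and results

In 1963 Arnold stated that a star with $n$ sufficiently light planets admits a positive measure set of quasi-periodic motions [2]. He proved this for two planets in the plane, and Robutel [18] treated two planets in space. The general case is due to Herman and Féjoz [9] and, by a different method, to Chierchia and Pinzari [4]. These theorems concern nearly circular, nearly coplanar orbits.

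Pinzari [15] then found tori with eccentricities up to $0.6627\ldots$, in a set of density close to one. In her theorem $a_n/a_1$ is of order $\alpha^{-c2^n}$ and the masses are at most $\alpha^N$. Both $N$ and the threshold for $\alpha$ depend on $n$.

In all these results the number of planets is fixed first and the constants are chosen afterwards. They leave open whether a single architecture, with a given planetary mass and a given ratio between consecutive axes as in the Titius–Bode rule, carries stable motions however many planets it contains.

KAM theory for large systems does not answer this question. Wayne's threshold for short range chains [19] decreases like a power of their length. The infinite dimensional theorems of [10, 16] require rapidly decaying couplings or amplitudes. The recent theorems for long range interactions [8, 6] require masses or actions that decay faster than every power. In a geometric chain of equal planets, the relative strength of the coupling does not decay. Moreover, the frequencies accumulate at zero, and the secular frequencies of inner planets resonate with the mean motions of outer ones.

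We give a positive answer. Let $m_0$ be the mass of the star. Denote by $a_j,e_j$ the semi-major axis and eccentricity of the $j$-th Jacobi ellipse. Denote by $\iota_j$ the angle between its angular momentum and the total angular momentum of the ellipses inside it.

**Theorem A.** *For every $\delta>0$ there is $\alpha_0>0$, depending only on $\delta$, with the following property. Let $0<\alpha<\alpha_0$ and let $n\ge2$ be arbitrary. Choose masses and semi-major axes with*
$$m_j\le\alpha^7m_0,\qquad \tfrac12\le \frac{m_{j+1}}{m_j}\le2,\qquad \frac\alpha2\le\frac{a_j^*}{a_{j+1}^*}\le\alpha\qquad(j\ge1).\tag{1.1}$$
*Choose $e_j^*\in[\delta,1-\delta]$ for $j\ge2$ and $\iota_j^*\in[\delta,\pi-\delta]$ for $j\ge3$, with*
$$\big(1-(e_{j-1}^*)^2\big)\big(1+\cos^2\iota_j^*\big)\le\tfrac{10}9-\delta\qquad(j\ge3),\tag{1.2}$$
*and put $e_1^*=\iota_2^*=0$. Then the spatial $(1+n)$-body problem has a set of positive Lebesgue measure filled by invariant tori with $3n-1$ rationally independent frequencies. On these tori, for all times and all $j$,*
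$$|a_j/a_j^*-1|,\quad|e_j-e_j^*|,\quad|\iota_j-\iota_j^*|\ \le\ \delta/2 .\tag{1.3}$$
*The frequency vectors of such tori fill a fraction at least $\exp(-n\alpha^{1/10000})$ of a box whose sides are comparable to the natural frequency scales (3.2), with constants depending only on $\delta$.*

**Corollary B.** *If infinite sequences satisfy the assumptions of Theorem A, then Newton's equations for infinitely many planets have a solution satisfying (1.3) for all times and all $j$. In particular, all the planets may have the same mass.*

Three remarks are in order.

First, for small $\delta$, condition (1.2) admits every inclination when $e^*_{j-1}>2/3$, and every eccentricity when $|\cos\iota^*_j|<1/3$. It excludes chains that are both nearly circular and nearly coplanar. It is used only to invert the frequency map with bounds independent of $n$.

Second, the fraction of frequencies tends to one as soon as $\alpha$ is below a fixed negative power of $n$. In phase space we prove positivity of the measure, and no density estimate. We do not compute $\alpha_0$, which is far from astronomical values.

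Third, several ingredients have precedents. Removing non-resonant harmonics while keeping resonant ones, scale by scale, comes from Koch's renormalization [13]. KAM schemes with linear convergence are due to Rüssmann, see [17], and counterterms go back to Moser [14]. Fractional moments of small denominators come from localization theory [1, 12]. The secular hierarchy in Deprit's variables, from the inside out, is the one used in [5]. Our task is to make these work on an unbounded ladder of time scales.

## 2. Jacobi vectors and Deprit's reduction

Take the gravitational constant equal to 1 and put
$$M_j=m_0+\dots+m_j,\qquad \mu_j=m_j/M_j,\qquad \mathfrak m_j=m_j(1-\mu_j).$$
Let $x_j$ be the position of body $j$ relative to the barycenter of the bodies $0,\dots,j-1$, and let $y_j=\mathfrak m_j\dot x_j$. The Hamiltonian is
$$\mathrm H=\sum_{j=1}^n\Big(\frac{|y_j|^2}{2\mathfrak m_j}-\frac{\mathfrak m_jM_j}{|x_j|}\Big)+\sum_{1\le i<j\le n}f_{ij},$$
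where
$$f_{ij}=m_j\Big(\frac{M_i}{|w|}-\frac{M_{i-1}}{|w+\mu_ix_i|}-\frac{m_i}{|w-(1-\mu_i)x_i|}\Big),\qquad w=x_j+\sum_{i<q<j}\mu_qx_q .$$
Indeed, the three denominators are the distances from body $j$ to the barycenter of $0,\dots,i$, to that of $0,\dots,i-1$, and to body $i$. Hence the sum over $i$ telescopes. Taylor's formula gives
$$f_{ij}=-m_j\mathfrak m_i\,\frac{3(x_i\cdot w)^2-|x_i|^2|w|^2}{2|w|^5}+O\Big(m_im_j\frac{|x_i|^3}{|w|^4}\Big).\tag{2.1}$$

Let $\Lambda_j=\mathfrak m_j\sqrt{M_ja_j}$ and let $\ell_j$ be the mean anomaly. Put
$$C_j=x_j\times y_j,\qquad S_j=C_1+\dots+C_j,\qquad \Gamma_j=|C_j|,\qquad \Psi_j=|S_j|.$$
The nodes are $\mathcal N_j=S_j\times C_j$ for $2\le j\le n$, $\mathcal N_1=\mathcal N_2$, and $\mathcal N_{n+1}=(0,0,1)\times S_n$. Let $\gamma_j$ be the angle about $C_j$ from $\mathcal N_j$ to the perihelion. For $j\ge2$, let $\psi_j$ be the angle about $S_j$ from $\mathcal N_{j+1}$ to $\mathcal N_j$.

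We use the following theorem [7, 3]. *Where $0<e_j<1$ and the nodes do not vanish, the pairs $(\Lambda_j,\ell_j)$, $(\Gamma_j,\gamma_j)$, $(\Psi_j,\psi_j)_{j\ge2}$, together with the vertical component of $S_n$ and the longitude of $\mathcal N_{n+1}$, are analytic canonical coordinates.* The last pair does not appear in $\mathrm H$, and we drop it.

Put $\psi_1=0$ and
$$g_j=\psi_j+\gamma_j,\qquad H_j=\Psi_j-\Gamma_j,\qquad h_j=-\gamma_j .$$
Since $\Gamma_jd\gamma_j+\Psi_jd\psi_j=\Psi_jdg_j+H_jdh_j$, planet $j$ is described by the canonical pairs $(\Lambda_j,\ell_j)$, $(\Psi_j,g_j)$ and, if $j\ge2$, $(H_j,h_j)$. The letter $l$ will run over these $3n-1$ pairs.

The triangle $S_j=S_{j-1}+C_j$ gives $\iota_j=\iota_j'+\iota_j''$, with
$$\cos\iota'_j=\frac{H_j(2\Psi_j-H_j)+\Psi_{j-1}^2}{2\Psi_j\Psi_{j-1}},\qquad \sin\iota''_j=\frac{\Psi_{j-1}}{\Gamma_j}\sin\iota'_j,\qquad \iota''_1:=0 .\tag{2.2}$$
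Let $\bar x_q$ be the position on the $q$-th ellipse, with the perihelion on the first axis. Let $\mathrm R_1,\mathrm R_3$ denote rotations about the first and third axes. In the frame $(\mathcal N_j,\cdot,S_j)$ we have $x_j=\mathrm R_1(\iota''_j)\mathrm R_3(\gamma_j)\bar x_j$ and, for $q<j$,
$$x_q=\mathrm R_1(-\iota'_j)\mathrm R_3(\psi_{j-1})\cdots\mathrm R_1(-\iota'_{q+1})\mathrm R_3(\psi_q)\,\mathrm R_1(\iota''_q)\mathrm R_3(\gamma_q)\bar x_q .\tag{2.3}$$

## 3. The planetary problem in these coordinates

In this section, and in §4.2, §5.5 and Appendix A, the constants $c,C$ and those implied by $O(\cdot)$ and $\asymp$ depend only on $\delta$. We always take $\alpha$ small in terms of $\delta$.

### 3.1. Scales

Put
$$\beta=\sqrt\alpha,\quad A_j=\mathfrak m_j\sqrt{M_ja_j^*},\quad \mathsf n_j=\sqrt{M_j/(a_j^*)^3},\quad E_{ij}=m_im_j\frac{(a_i^*)^2}{(a_j^*)^3},$$
and rescale so that $\mathsf n_1=1$. For a pair $i<j$ write $\Delta=j-i$. By (1.1),
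$$\frac{A_{j-1}}{A_j}\asymp\beta,\quad\frac{\mathsf n_{j+1}}{\mathsf n_j}\asymp\beta^3,\quad\frac{\mu_{j+1}}{\mu_j}\asymp1,\quad\frac{E_{ij}}{A_i}\asymp\frac{\mu_j\mathsf n_j^2}{\mathsf n_i}\le C^\Delta\mu_j\mathsf n_j\beta^{3\Delta}.\tag{3.1}$$
Each pair $l$ has an action scale $\mathcal A_l$ and a frequency scale $\Omega_l$:
$$\begin{array}{c|cccc}l&\Lambda_j&H_j&\Psi_j\ (j\ge2)&\Psi_1\\\hline \mathcal A_l&A_j&A_{j-1}&A_j&A_1\\ \Omega_l&\mathsf n_j&\mu_j\mathsf n_j\beta^3&\mu_j\mathsf n_j\beta^4&\mu_2\mathsf n_2\beta^3\end{array}\tag{3.2}$$

### 3.2. The quadrupolar terms and the innermost pair

For $i=j-1$, the average of the main term of (2.1) over the two mean anomalies is classical [11]:
$$Q_j=-k_j\frac{\Lambda_j^3}{\Gamma_j^3}\Big[(2+3e_{j-1}^2)(3\cos^2\iota-1)+15e_{j-1}^2\sin^2\iota\cos2\varpi\Big],\qquad k_j=\frac{m_j\mathfrak m_{j-1}a_{j-1}^2}{16a_j^3}.\tag{3.3}$$
Here $\iota$ is the mutual inclination of the two ellipses, and $\varpi$ is the argument of the inner perihelion from their common node. In particular, $Q_j$ does not depend on $h_j$.

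For $j=2$ we have $\iota=\iota_2$ and $\varpi=g_1$. With $x=\Psi_1/\Lambda_1$, $y=H_2/\Lambda_1$ and $\epsilon=\Lambda_1/\Psi_2=O(\beta)$,
$$\cos\iota_2=\frac{2y-\epsilon(x^2+y^2)}{2x(1-\epsilon y)} .$$
Put $u=1-x$ and $v=x-y$. At $\epsilon=0$, the bracket in (3.3) equals
$$4+12u-12v-6u^2-48uv+6v^2+60uv\cos2g_1+O_3(u,v).$$
Its $x$-derivative does not vanish near $u=v=\epsilon=0$, so its level curves are graphs over $g_1$.

We pass to the corresponding action-angle variables, by a generating function $\Psi_1g_1+\Lambda_1\mathcal S(g_1;\Psi_1/\Lambda_1,H_2/\Lambda_1,\epsilon)$ with $\mathcal S$ analytic and periodic in $g_1$. This keeps the other actions, shifts $\ell_1$ and $h_2$ by bounded analytic functions, and shifts $g_2$ by $O(\beta^2)$. From now on $\Psi_1,g_1,u,v$, and the shifted angles, refer to the new variables.

Then $Q_2$ contains no angle. The oscillating term above has order two and zero mean, so the bracket becomes $\mathcal W(u,v)+O(\beta)$, where
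$$\mathcal W=4+12u-12v-6u^2-48uv+6v^2+O_3(u,v).\tag{3.4}$$
Fix $u^*,v^*>0$, small in terms of $\delta$. At $\epsilon=0$, the lines $e_1=0$ and $\iota_2=0$ are level curves. Hence, for $(u,v)$ near $(u^*,v^*)$ and $\beta$ small, $e_1$ and $\iota_2$ stay in a compact subset of $(0,\delta/2)$.

### 3.3. A domain of holomorphy

We parametrize the actions by the list $\xi$ consisting of
$$\Lambda_j/A_j,\qquad u,\ v,\qquad \mathsf x_j=\Psi_j/\Lambda_j\ \ (j\ge2),\qquad \mathsf c_j=H_j/\Psi_{j-1}\ \ (j\ge3).$$
Let $\mathcal X$ be a closed sup-norm ball, of radius small in terms of $\delta$, around the point $\xi^*$ with coordinates $1$; $u^*,v^*$; $\sqrt{1-(e_j^*)^2}$; $\cos\iota_j^*$. For $\xi\in\mathcal X$, let $I_l$ be the deviations of the actions from their values at $\xi$, and let $\varphi_l$ be the angles. Put
$$\bar f_2=-k_2\,\mathsf x_2^{-3}\,\mathcal W(u,v),\qquad\bar f_j=-k_j\,\mathsf x_j^{-3}(5-3\mathsf x_{j-1}^2)(3\mathsf c_j^2-1)\quad(j\ge3).$$

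**Lemma 3.1.** *There are $c>0$ and $0<s\le1$, depending only on $\delta$, such that the following holds for $\xi\in\mathcal X$ on the domain $|I_l|\le c\mathcal A_l$, $|\operatorname{Im}\varphi_l|\le4s$.*

1. *The function $f_{ij}$ is holomorphic and $|f_{ij}|\le C^\Delta E_{ij}$. It involves only the planets $i-1,\dots,j$, and neither $g_j$ nor $(H_{i-1},h_{i-1})$.*
2. *Up to $O(C^\Delta\beta E_{ij})$, it is independent of the pairs with $\mathcal A_l=A_{i-1}$.*
3. *The average of $f_{j-1,j}$ over the mean anomalies is $Q_j$ plus a remainder. Statements 1 and 2 hold for $Q_j$, and hold for the remainder with an additional factor $\beta^2$.*
4. *The average of $f_{j-1,j}$ over all angles is $\bar f_j+O(\beta E_{j-1,j})$.*

*Proof.* The vector $\bar x_q/a_q$ is real-analytic in $(e_q,\ell_q)\in(0,1)\times\mathbb T$. By (2.2), $\iota''_q=O(\beta)$, and $\sin\iota'_q$ stays away from 0. Thus every factor in (2.3) extends holomorphically, with a uniform bound, to a domain of the stated form. There $\|x_q\|\le C^{1+j-q}a_q^*$, $|x_j\cdot x_j|\asymp(a_j^*)^2$ and $w=x_j+O(\alpha a_j^*)$. So (2.1) holds on this domain and gives 1.

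For $i\ge2$, replace $\iota''_i$ by $0$ and $\Gamma_i$ by $\Psi_i$. If $i=2$, also suppress the shift of $g_2$. This changes $x_i$ by $O(C^\Delta\beta a_i^*)$. Since $\mathrm R_3(\psi_i)\mathrm R_3(\gamma_i)=\mathrm R_3(g_i)$, it removes all dependence on the pairs in 2. The same argument applies to each of the two terms of (2.1), which gives 3.

For $j\ge3$, this replacement turns $\iota$ into $\iota_j$ and $\varpi$ into $g_{j-1}$ in (3.3). Since $\cos\iota_j=\mathsf c_j+O(\beta)$, statement 4 follows. For $j=2$ it follows from §3.2. ∎

Let $\omega^0(\xi)$ be the gradient, with respect to the actions, of the average of $\mathrm H$ over all angles. The following is proved in Appendix A.

**Proposition 3.2.** *There are $\eta>0$, depending only on $\delta$, a vector $\omega^*$, and a continuous map*
$$\mathcal T_0:\ \mathcal X\times\{\omega':|\omega'_l-\omega^*_l|\le\eta\Omega_l\}\to\mathcal X,$$
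*such that $\xi=\mathcal T_0(\xi,\omega')$ implies $\omega^0(\xi)=\omega'$.*

## 4. Kolmogorov tori for any number of planets

### 4.1. A multi-scale KAM theorem

Fix $\kappa=10^{-3}$, $\theta=10^{-2}$, $0<s\le1$, and a large perfect square $\rho$ with $\rho^{\kappa/2}\ge2$. The iteration has steps $t=0,1,2,\dots$, and step $t$ treats frequencies of size $\rho^{-t}$.

Let $l$ range over any finite set. Each $l$ carries a radius $r_l>0$ and two integers $\tau_l,p_l\ge1$. The integer $\tau_l$ is the step at which we begin to select $\omega_l$. The integer $p_l$ is the step around which the variables $l$ matter. Fix also $G\ge1$, and put
$$d=\max_l(\tau_l-p_l)_+,\qquad\Theta=\rho^{(1+2\kappa)d}.$$

We say that $\tau$ is *refreshed* at time $t\ge1$ if $0\le t-\tau<2^{1+\mathrm v(t)}$, where $2^{\mathrm v(t)}$ is the largest power of 2 dividing $t$. In particular, $\tau$ is refreshed at time $\tau$.

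**Lemma 4.1.** *If $\tau$ is refreshed at time $t$, so is every $\tau'\in[\tau,t]$. Let $t^-$ and $t^+$ be the previous and next refresh times of $\tau$, with $t^-=\tau-1$ if $t=\tau$. Put $\mathsf g=t-t^-$. Then $t-\tau<3\mathsf g$ and $t^+-t\le6\mathsf g$.*

*Proof.* The first claim is clear. If $t>\tau$, then $t$ and $t^-$ are both divisible by a power of 2 exceeding $(t^--\tau)/2$. So $t^--\tau<2\mathsf g$, and $t-\tau<3\mathsf g$. The least power of 2 exceeding $t-\tau$ is at most $6\mathsf g$, and its first multiple after $t$ is a refresh time. ∎

Define
$$r_l(t)=r_l\,\rho^{-(1+2\kappa)(t-\tau_l)_+},\qquad G_l(t)=\min\{G,\rho^{(t-\tau_l)_+/2}\},$$
$$\delta_l(t)=\tfrac s{12}\big(\rho^{-\kappa|t-p_l|/2}+\rho^{-\kappa|t-\tau_l|/2}\big),\qquad s_l(t)=s+2\sum_{t'\ge t}\delta_l(t')\le2s .$$

Consider a non-constant monomial $\mathsf m=I^\nu e^{\mathrm ik\cdot\varphi}$; additive constants are always discarded. Put $|\mathsf m|_l=\nu_l+|k_l|$, and call $\{l:|\mathsf m|_l>0\}$ its support. Set
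$$\tau(k)=\min_{k_l\ne0}\tau_l,\qquad\underline t=\min_{\rm supp}p_l,\qquad\overline t=\max\Big\{\max_{\rm supp}p_l,\ \max_{k_l\ne0}\tau_l\Big\},$$
with $\tau(0)=\infty$, and
$$Y_t(\mathsf m)=r(t)^\nu\max\Big\{\max_{\nu_l>0}\frac1{G_l(t)r_l(t)},\ \max_{k_l\neq0}\frac1{r_l(t)}\Big\}.$$
Put $W_t(k)=1$ if $t<\tau(k)$. Otherwise put
$$W_t(k)=\rho^{(t-\tau(k))/2+5(t^+-t-1)},$$
where $t^+$ is the first refresh time of $\tau(k)$ after $t$. By Lemma 4.1, $W_t$ is a non-increasing function of $\tau(k)$. Also $W_t(k)\ge G_l(t)$ whenever $k_l\ne0$.

The two weights we use are
$$w_t(\mathsf m)=\rho^t\,Y_t\;e^{\sum_ls_l(t)|\mathsf m|_l}\;\rho^{(1+2\kappa)(\overline t-t)_++\kappa(t-\underline t)_+}\,W_t(k),\qquad\hat w_t=\rho^{-(\underline t-t)_+/2}\,w_t .$$
The factor $\rho^tY_t$ compares the vector field of $\mathsf m$ with the current frequency scale. The factor containing $\overline t$ requires it to be small also on the slowest scale that it involves. The factor $W_t$ pays in advance for its growth until the next refresh time.

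For a series $f=\sum f_{\nu k}I^\nu e^{\mathrm ik\cdot\varphi}$ depending on parameters, put
$$\|f\|_t^\theta=\sum_k\Big(\sup_{\rm parameters}\sum_\nu|f_{\nu k}|\,w_t(\mathsf m)\Big)^\theta .$$
Define $|f|_t\le\|f\|_t$ in the same way with $\hat w_t$. Write $f^0$ for the average over the angles and $f^*=f-f^0$. Split $f^*=f^{\le t}+f^{>t}$ according to whether $\tau(k)\le t$ or $\tau(k)>t$.

We consider real Hamiltonians
$$(\omega+b)\cdot I+K(I;\xi)+F(I,\varphi;\xi),\qquad K=\sum_l\sum_{q\ge2}K_{lq}I_l^q,\qquad F^0=O(|I|^2).\tag{4.1}$$
Their coefficients are continuous in $\xi$, which ranges over a compact convex set $\mathcal X$ of finite dimension.

**Theorem 4.2.** *There are $\rho$ and $\varepsilon_0>0$, depending only on $s$, with the following property. Let $z>0$ satisfy $Gz\le\varepsilon_0$ and $\Theta z^2\le\varepsilon_0$. Assume that, for all $\xi$, $l$ and $t\ge0$,*
$$\sum_{q\geq 2} q|K_{lq}|(e^{3s}r_l)^{q-1}\le\varepsilon_0\rho^{-\tau_l},\qquad|F^0|_t\le\varepsilon_0,\qquad\varepsilon_t:=|F^{>t}|_t\le\varepsilon_0z .\tag{4.2}$$
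*Then every box $B_0$ with sides $\rho^{1/2-\tau_l}$ contains a set $\mathcal G$ of relative measure at least $\exp\big(-2\sum_t(\varepsilon_t/z)^\theta\big)$, such that the following holds.*

*Let $\omega\in\mathcal G$, and let $\mathcal T:\mathcal X\times\{|b_l|\le\rho^{-\tau_l}\}\to\mathcal X$ be continuous. Then there is $(\xi,b)$ with $\xi=\mathcal T(\xi,b)$ for which (4.1) has an invariant Lagrangian torus*
$$\varphi\mapsto(V(\varphi),\varphi+U(\varphi))$$
*with flow $\dot\varphi=\omega$. The functions $U,V$ are analytic for $|\operatorname{Im}\varphi_l|<s$, where $|V_l|\le e^{2s}r_l$ and $|U_l|\le s/2$.*

### 4.2. Proof of Theorem A

Take $s$ from Lemma 3.1, and $\rho,\varepsilon_0$ from Theorem 4.2. Make the following choices.

- $\tau_l$ is the least integer with $\rho^{1/2-\tau_l}\le\eta\Omega_l/4$. Thus $\rho^{-\tau_l}\asymp\Omega_l$.
- For the pairs of planet $j\ge2$, $p_l=p^{(j)}$ is the least integer with $\rho^{-p^{(j)}}\le\mu_j\mathsf n_j\beta^{1.6}$. For planet 1 we use $p^{(1)}=p^{(2)}$.
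- $r_l=\beta^{0.6}\mathcal A_l$, $\ G=\beta^{-1/2}$, $\ z=\beta^{1.3}$.

Then $\rho^d\le C\beta^{-2.4}$. So $Gz=\beta^{0.8}$ and $\Theta z^2\le C\beta^{0.19}$ are both small.

Expand $\mathrm H$ at $\xi$ as $\omega^0(\xi)\cdot I+K+F$. Here $K$ is the nonlinear part of the Keplerian terms $-\mathfrak m_j^3M_j^2/(2\Lambda_j^2)$, and $F$ is $\sum f_{ij}$ minus the linear part of its average. The first sum in (4.2) is $O(\beta^{0.6}\rho^{-\tau_l})$. Let $T_j$ be the value of $\tau_l$ for the pair $(\Psi_j,g_j)$, $j\ge2$. These integers are distinct.

**Proposition 4.3.** *For all $t\ge0$,*
$$|F^0|_t\le C\beta^{0.06},\qquad|F^{>t}|_t^\theta\le C\beta^{1.36\,\theta}\sum_{j\ge2}\rho^{-\kappa\theta|t-T_j|}.$$

This is proved in §5.5. It shows that (4.2) holds for $\alpha<\alpha_0(\delta)$, and that
$$2\sum_t(\varepsilon_t/z)^\theta\le Cn\beta^{0.0006}\le n\alpha^{1/10000}.$$
Apply Theorem 4.2 with $B_0$ centered at $\omega^*$ and $\mathcal T(\xi,b)=\mathcal T_0(\xi,\omega+b)$. At the resulting point $\omega+b=\omega^0(\xi)$, so (4.1) is the planetary Hamiltonian.

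Thus each $\omega\in\mathcal G$ is the frequency of an invariant torus whose actions lie within $O(\beta^{0.6}\mathcal A_l)$ of a point of $\mathcal X$. This gives (1.3). Almost every $\omega$ is rationally independent. By Appendix B, the corresponding tori fill a set of positive measure, and this persists when we restore the pair dropped in §2. ∎

*Proof of Corollary B.* For each $n$ take a solution given by Theorem A. For fixed $j$, the positions and velocities of the first $j$ planets relative to the star are bounded, uniformly in $n$ and in time. Their mutual distances are bounded below. Planet $q>j$ stays at distance at least $ca_q^*$ from these bodies, so the series of attractions converge uniformly. The Arzelà–Ascoli theorem and a diagonal argument give the solution. ∎

## 5. Proofs

In §§5.1–5.4 we prove Theorem 4.2, and $C$ depends only on $s$ and $\rho$. The $\theta$-th powers of our quasi-norms are subadditive. It therefore suffices to prove bilinear estimates for pairs of monomials.

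### 5.1. Poisson brackets

Fix $t$, and omit it from the notation when possible. Put
$$N(\mathsf m)=1+\sum_l\delta_l(t)|\mathsf m|_l,\qquad\lambda_t(k)=\rho^{-t+(t-\tau(k))_+/2}.$$
We let $N$ and $\lambda=\lambda_t$ act on series by multiplying coefficients. For $\sigma\in[0,1]$, a subscript $\sigma$ means that the weight is multiplied by $e^{-\sigma(N-1)}$. Then
$$|Nf|_{\sigma'}\le|f|_\sigma/(\sigma'-\sigma)\qquad(\sigma'>\sigma),\tag{5.1}$$
and likewise for $\|\cdot\|$. Put $\langle f\rangle_\sigma=|f^0|_\sigma+G|f^*|_\sigma$. Our sign convention is $\{f,\chi\}=\partial_\varphi f\cdot\partial_I\chi-\partial_If\cdot\partial_\varphi\chi$.

**Lemma 5.1.** *If $\chi^0=0$, then*
$$\|\{f,\chi\}\|_\sigma\le C|\lambda N\chi|_\sigma\langle Nf\rangle_\sigma,\qquad\|\{f,\chi\}^0\|_\sigma\le C|\lambda N\chi|_\sigma|Nf^*|_\sigma .$$

The left sides carry the strong weight, and the right sides only the weak one.

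*Proof.* The bracket of two monomials $\mathsf m,\mathsf m'$ is a sum of terms $\pm\mathrm ik_l\nu'_l\,\mathsf m''$, with $\mathsf m''=\mathsf m\mathsf m'/I_l$, and of the symmetric terms. Suppose $k_l\nu_l'\ne0$.

The maximum in the definition of $Y(\mathsf m'')$ is at most the larger of the corresponding maxima for $\mathsf m$ and $\mathsf m'$. The smaller of these is at least $1/(G_l(t)r_l(t))$. Hence $Y(\mathsf m'')\le G_lY(\mathsf m)Y(\mathsf m')$.

Similarly, each of the factors $\rho^{(1+2\kappa)(\overline t-t)_+}$, $\rho^{\kappa(t-\underline t)_+}$ and $W$ is, at $\mathsf m''$, at most the larger of its values at $\mathsf m$ and $\mathsf m'$. The smaller values are at least $\rho^{(1+2\kappa)(p_l-t)_+}$, $\rho^{\kappa(t-p_l)_+}$ and $1$, respectively. The exponential factor is submultiplicative. Passing from $w$ to $\hat w$ on both monomials costs at most $\rho^{(p_l-t)_+}$. Therefore
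$$w(\mathsf m'')\le\rho^{-t}G_l\,\rho^{-\kappa|t-p_l|}\,\hat w(\mathsf m)\hat w(\mathsf m')\le C\rho^{-t}G_l\,\delta_l^2\,\hat w(\mathsf m)\hat w(\mathsf m').$$
The sum over $l$ is controlled by $\sum_l\delta_l^2|\mathsf m|_l|\mathsf m'|_l\le N(\mathsf m)N(\mathsf m')$.

It remains to account for $G_l$. For the bracket with $f^*$, use $G_l\le G$. For the bracket with $f^0$, the monomial $\mathsf m$ belongs to $\chi$, and $\rho^{-t}G_l\le\lambda_t(k)$. If $\mathsf m''$ has no angles, then its factor $W$ equals 1, and the unused factor $W(k)\ge G_l$ absorbs $G_l$. ∎

### 5.2. Removing the non-resonant terms

Given $\omega$, call a monomial *resonant* at time $t$ if $k=0$ or
$$|k\cdot\omega|<\lambda_{t+1}(k)N(\mathsf m).$$
Let $\Pi=\Pi_t$ be the projection onto resonant monomials. It depends on no parameter other than $\omega$, and it does not increase any of our norms. Put $\mathrm h=\omega\cdot I+K$ and
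$$\mathcal D_{t,\sigma}=\{|I_l|<r_l(t)e^{s_l(t)-\sigma\delta_l(t)},\ |\operatorname{Im}\varphi_l|<s_l(t)-\sigma\delta_l(t)\}.$$

**Lemma 5.2.** *Suppose $\varepsilon=\langle P\rangle_{\sigma=0}$ is small enough, and put $x=|P^*|_{\sigma=0}$. Then there is a real-analytic canonical map $\Phi:\mathcal D_{t,1}\to\mathcal D_{t,0}$ such that*
$$(\mathrm h+P)\circ\Phi=\mathrm h+\Pi P+Q,\qquad Q=\Pi Q,\qquad\|Q\|_{\sigma=1}\le C\varepsilon x,\qquad\|Q^0\|_{\sigma=1}\le Cx^2 .$$
*It moves $\varphi_l$ by at most $CGx\,\delta_l(t)$. For fixed $\omega$, the coefficients of $Q$ depend continuously on the other parameters if those of $P$ do.*

*Proof.* Let $f=\sum f_{\mathsf m}\mathsf m$ contain only non-resonant monomials. Put
$$\chi=\sum\frac{f_{\mathsf m}\,\mathsf m}{\mathrm ik\cdot(\omega+\partial_IK)},\qquad\text{so that}\quad\{\mathrm h,\chi\}=-f .$$
By (4.2), the sum of the absolute Taylor terms of $\partial_{I_l}K$ at radius $e^{3s}r_l(t)$ is at most
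$$\varepsilon_0\rho^{-t-2\kappa|t-\tau_l|}\le\tfrac12\rho^{-t-1}\delta_l .$$
If $k_l\ne0$, multiplying $\mathsf m$ by $I_l$ multiplies $N\hat w$ by at most $e^{3s}r_l(t)$. Expanding the denominator in a geometric series therefore gives
$$|\lambda N\chi|_\sigma\le2\rho|f|_\sigma .$$
For $l$ in the support of $\mathsf m$, the last power of $\rho$ in $\hat w$ is at least $\rho^{\kappa|t-p_l|}\ge\delta_l^{-2}/C$. Hence, on $\mathcal D_{t,\sigma}$,
$$|\partial_{I_l}\chi|\le CG\delta_l|f|_\sigma,\qquad|\partial_{\varphi_l}\chi|\le Cr_l(t)\delta_l|f|_\sigma .\tag{5.2}$$

Let $\sigma_q=1-1/(q+1)$, $\eta_q=\sigma_{q+1}-\sigma_q$ and $P_0=P$. Given $P_q$, put $f_q=P_q-\Pi P_q$ and $x_q=|f_q|_{\sigma_q}$. Let $\chi_q$ be associated with $f_q$ as above. Let $\phi_q$ be its time-one map and $\mathcal L=\{\cdot,\chi_q\}$. Then $(\mathrm h+P_q)\circ\phi_q=\mathrm h+P_{q+1}$, where
$$P_{q+1}=\Pi P_q+D_q,\qquad D_q=\{\mathcal E_q,\chi_q\},\qquad\mathcal E_q=\sum_{j\ge0}\mathcal L^j\Big(\frac{P_q}{(j+1)!}-\frac{f_q}{(j+2)!}\Big).$$
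We claim that, for a constant $C_1$, and provided $C_1\varepsilon\le1/2$,
$$x_q\le2^{-q}x,\qquad\|D_q\|_{\sigma_{q+1}}\le C_1\varepsilon x_q,\qquad\|D_q^0\|_{\sigma_{q+1}}\le C_1xx_q .\tag{5.3}$$

Assume (5.3) for smaller indices. The first bound follows from $f_q=(1-\Pi)D_{q-1}$. Since $Gx\le\varepsilon$, the quantity $Gx_q/\eta_q$ is uniformly small. By (5.2), the flow of $\chi_q$ then maps $\mathcal D_{t,\sigma_{q+1}}$ into $\mathcal D_{t,\sigma_q}$ for complex times of modulus at most 2. This justifies the Lie series.

The function $P_q$ is a sum of projections of $P,D_0,\dots,D_{q-1}$. Apply (5.1) to these with the respective losses $\eta_0,\eta_1,\dots,\eta_q$. This gives, with $C$ independent of $q$ and $C_1$,
$$\langle P_q\rangle_{\sigma_q}+\langle NP_q\rangle_{\sigma_{q+1}}\le C\varepsilon,\qquad|NP_q^*|_{\sigma_{q+1}}\le Cx .$$
Next apply Lemma 5.1 $j$ times with loss $\eta_q/(2j)$, and (5.1) once more with loss $\eta_q/2$. For $j\ge1$ we get
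$$\|N\mathcal L^jP_q\|_{\sigma_{q+1}}\le C\eta_q^{-1}\,j!\,(Cx_q/\eta_q)^jG^{j-1}\varepsilon,$$
and the same bound for $f_q$. So the terms with $j\ge1$ contribute at most $C\varepsilon x_q\eta_q^{-2}\le C\varepsilon x$ to $N\mathcal E_q$. Hence $\langle N\mathcal E_q\rangle\le C\varepsilon$ and $|N\mathcal E_q^*|\le Cx$ at $\sigma_{q+1}$. Lemma 5.1 now proves (5.3).

Take $Q=\Pi\sum_qD_q$, and let $\Phi$ be a limit of the bounded maps $\phi_0\circ\dots\circ\phi_q$. The displacement bound follows from (5.2). All series converge uniformly in the parameters on smaller domains, which gives continuity. ∎

### 5.3. Random choice of the frequencies

At time $t$, divide the $l$-th side of $B_0$ into intervals of length
$$u_l(t)=\rho^{-(t'+\tau_l)/2}.$$
Here $t'$ is the last refresh time of $\tau_l$ not exceeding $t$, or $t'=\tau_l-1$ if there is none. These partitions are nested, since $\sqrt\rho$ is an integer.

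Choose $\omega$ uniformly in $B_0$, and let $B_t$ be the cell containing it at time $t$. In norms at time $t$, the supremum over the frequency is taken over $B_t$.

**Lemma 5.3.** *Let $\rho$ be large in terms of $s$. Suppose $f$ is defined for frequencies in $B_t$, with $f^0=0$ and $f=\Pi_tf$. Then*
$$\mathbb E\big(\|f\|_{t+1}^\theta\mid B_t\big)\le\tfrac14\|f\|_{t,\sigma=1}^\theta .$$
*If $f=f^{\le t+1}$, the same holds for $|\cdot|$.*

*Proof.* We treat each $k$ separately. Write $\tau=\tau(k)$, and let $N$ refer to time $t$.

In passing from $(t,\sigma=1)$ to $t+1$, the exponential factor in the weight is multiplied by $e^{-(N-1)}$. The factor $Y$ grows by at most $\rho^{1+2\kappa}$, and does not grow if $t<\tau$. Apart from the term $5(t^+-t-1)$ in $W$, both weights grow by at most $\rho^4$.

*Case 1: $\tau>t+1$.* Then $\overline t>t$ and $W=1$. The strong weight is multiplied by at most $\rho^{1-(1+2\kappa)+\kappa}=\rho^{-\kappa}$. This suffices for large $\rho$.

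*Case 2: $\tau\le t$, and $\tau$ is not refreshed at $t+1$.* Both weights are multiplied by at most $\rho^{4-5}$.

*Case 3: $\tau$ is refreshed at $t+1$.* Let $\mathsf g$ be the gap of Lemma 4.1 at that time. Both weights are multiplied by at most $\rho^{34\mathsf g}e^{-(N-1)}$. We show that $N$ is usually large.

Put $\lambda=\lambda_{t+1}(k)=\rho^{-(t+1+\tau)/2}$ and $L=(12/s)\rho^{2\kappa\mathsf g}$. We claim that
$$u_l(t+1)\le L\lambda\,\delta_l(t)\qquad\text{whenever }k_l\ne0 .$$
If $\tau_l\le t+1$, then $\tau_l$ is refreshed at $t+1$, by Lemma 4.1. So $u_l(t+1)\le\lambda$, and $|t-\tau_l|\le3\mathsf g$ gives $L\delta_l(t)\ge1$. If $\tau_l\ge t+2$, then $u_l(t+1)\le\lambda\rho^{3/2-(\tau_l-t)}$, and the claim follows again.

Consequently, $k\cdot\omega$ varies by at most $L\lambda N$ on $B_{t+1}$. If a monomial is resonant for some frequency in $B_{t+1}$, then our random $\omega$ satisfies
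$$N\ge\frac{|k\cdot\omega|}{(L+1)\lambda}.$$
Choose $l$ with $k_l\ne0$ and $\tau_l=\tau$. Given $B_t$ and the other coordinates, $\omega_l$ is uniform on an interval of length $\lambda\rho^{\mathsf g/2}$. Therefore
$$\mathbb E\exp\Big(-\frac{\theta|k\cdot\omega|}{(L+1)\lambda}\Big)\le\frac{2(L+1)}{\theta}\,\rho^{-\mathsf g/2}.$$
The $k$-th term is thus multiplied, in expectation, by at most $C(s)\rho^{(0.34+0.002-0.5)\mathsf g}$. This is at most $1/4$ for large $\rho$. ∎

We also need the monomials with $k=0$ and $|\nu|\ge2$. As in Case 1, their strong weight is multiplied by at most $\rho^{-\kappa}$ when $t<\overline t$. The same holds when $t\ge\overline t$ and $t\ge\tau_l$ on the support, because $Y$ then gains $\rho^{-(1+2\kappa)}$. At most $d$ steps remain, and each costs at most $\rho^{1+\kappa}$. Hence
$$w_{t'}(\mathsf m)\le\Theta\,\rho^{-\kappa(t'-t)}\,w_t(\mathsf m)\,e^{-(N-1)}\qquad(t'>t).\tag{5.4}$$

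### 5.4. Proof of Theorem 4.2

*The iteration.* We introduce free parameters $b_t$ in the compact convex sets $\mathcal B_t=\{b:|b\cdot I|_t\le\varepsilon_0\}$. For $t=0$ we require in addition $|b_l|\le\rho^{-\tau_l}$. We construct
$$\mathcal H_t=\mathrm h+b_t\cdot I+F_t+R_t,\qquad F_0=F,\quad R_0=0 .$$
Apply Lemma 5.2 to $P=b_t\cdot I+F_t+R_t$, obtaining $\Phi_t$ and $Q_t$. Let $v_t\cdot I$ be the linear part of $Q_t^0$, and put
$$F_{t+1}=\Pi_tF_t,\qquad R_{t+1}=\Pi_tR_t+Q_t-v_t\cdot I .$$
Then $\mathcal H_t\circ\Phi_t=\mathcal H_{t+1}$ whenever $b_{t+1}=b_t+v_t$. All norms include the supremum over $\xi$ and over the parameters $b_0,b_1,\dots$

Define
$$Z_t=z^{-\theta}\big(|F_t^{\le t}|_t^\theta+\|R_t^*\|_t^\theta\big),\qquad\varsigma_t=(\varepsilon_t/z)^\theta\le\tfrac12 .$$
Thus $Z_0=0$. We continue the construction as long as $Z_t\le1$.

Suppose $Z_0,\dots,Z_t\le1$. Then $x^\theta=|P^*|_t^\theta\le z^\theta(Z_t+\varsigma_t)$, so $x\le Cz$. At the earlier steps, $\|Q_{t'}^0\|_{t',\sigma=1}\le Cz^2$, so (5.4) gives $\|R_t^0\|_t\le C\Theta z^2$. Therefore $\langle P\rangle\le C\varepsilon_0$, and Lemma 5.2 applies. Together with Lemma 5.3 it gives, for small $\varepsilon_0$,
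$$\mathbb E(Z_{t+1}\mid B_t)\le\tfrac14\big(1+(C\varepsilon_0)^\theta\big)(Z_t+\varsigma_t)\le\tfrac12(Z_t+\varsigma_t).$$

*The set $\mathcal G$.* Let $J_t=1-Z_t$ if $Z_0,\dots,Z_t\le1$, and let $J_t=0$ otherwise. For $Z,\varsigma\in[0,1]$ we have $1-\frac12(Z+\varsigma)\ge(1-Z)(1-\varsigma)$. Hence
$$\mathbb E(J_{t+1}\mid B_t)\ge(1-\varsigma_t)J_t .$$
So the event $\mathcal G=\{Z_t\le1\text{ for all }t\}$ has probability at least $\prod(1-\varsigma_t)\ge\exp(-2\sum\varsigma_t)$.

*The counterterms.* Fix $\omega\in\mathcal G$. We have $\sum_l|v_{t,l}|\,w_t(I_l)\le Cz^2$, where, up to a bounded factor,
$$w_t(I_l)=G_l(t)^{-1}\rho^{\max(t,p_l)+2\kappa(p_l-t)_++\kappa(t-p_l)_+}.$$
Considering $t\le\tau_l$ and $t>\tau_l$ separately gives $G_l(t)\rho^{-\max(t,p_l)}\le\rho^{d-\tau_l}$. Thus
$$\sum_t|v_{t,l}|\le C\Theta z^2\rho^{-\tau_l}\le\rho^{-\tau_l}.$$
Considering $t\ge p_l$ and $t<p_l$ separately gives $\hat w_t(I_l)\le CG\rho^{-(t'-t)/4}w_{t'}(I_l)$ for $t'\ge t$. Thus
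$$\sum_{t'\ge t}|v_{t'}\cdot I|_t\le CGz^2\le\varepsilon_0 .$$
It follows that, for each $T$, the continuous map
$$\big(\xi,(b_t)_{t<T}\big)\longmapsto\Big(\mathcal T(\xi,b_0),\ \big(-\textstyle\sum_{t\le t'<T}v_{t'}\big)_{t<T}\Big)$$
sends $\mathcal X\times\prod_{t<T}\mathcal B_t$ into itself. By Brouwer's theorem it has a fixed point. At that point $b_{t+1}=b_t+v_t$, with $b_T=0$.

*The torus.* At this fixed point, $\Phi^T=\Phi_0\circ\dots\circ\Phi_{T-1}$ maps $\mathcal D_{T,0}$ into $\mathcal D_{0,0}$. It conjugates (4.1), with $b=b_0$, to $\mathrm h+F_T+R_T$. It moves each angle by at most $CGz\sum_t\delta_l(t)\le s/2$.

We now allow constants to depend on all the data except $T$. On the real torus $I=0$, the bound $|F_T+R_T|_T\le C$ gives
$$\dot\varphi_l=\omega_l+O(\rho^{-T}),\qquad\dot I_l=O(\rho^{-T}r_l(T)).$$
Cauchy's estimates there give $\partial_\varphi\Phi^T=O(1)$ and $\partial_{I_l}\Phi^T=O(1/r_l(T))$. So the Lagrangian torus $\Phi^T(0,\cdot)$ satisfies the invariance equation up to $O(\rho^{-T})$.

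Pass to a subsequence along which $(\xi,b_0)$ converges and, by Montel's theorem, so does $\Phi^T(0,\cdot)$. The limit is the required torus. ∎

### 5.5. Proof of Proposition 4.3

Fix $i<j$, and write $\Omega=\mu_j\mathsf n_j$, $T^+=T_j$ and $T^-=p^{(i-1)}$, with $p^{(0)}=p^{(2)}$. Every monomial of $f_{ij}$ has $T^-\le\underline t\le\overline t\le T^+$. By (3.1),
$$\rho^{-T^-}\le C^\Delta\Omega\,\beta^{-3\Delta-1.4},\qquad\rho^{T^+-T^-}\le C^\Delta\beta^{-9\Delta}.$$

Let $t\le T^+$ and $t<\tau(k)$, so that $W_t=1$. Considering $t\ge T^-$ and $t<T^-$ separately, we obtain
$$2\kappa(\overline t-t)_++\kappa(t-\underline t)_+-\tfrac12(\underline t-t)_+\le4\kappa(T^+-T^-)-\kappa|T^+-t|-\tfrac14(T^--t)_+ .$$
Therefore
$$\hat w_t\le C^\Delta\beta^{-0.04\Delta}\rho^{-\kappa|t-T_j|}\cdot\Big[\rho^{\max(t,\overline t)-(T^--t)_+/4}\;Y_t\,e^{2s\sum_l|\mathsf m|_l}\Big].\tag{5.5}$$

The function $f_{ij}$ depends on $O(\Delta)$ variables, so Cauchy's estimates in our quasi-norm cost a factor $C^\Delta$. Each power of an action gains $C\beta^{0.6}$, and the division by a radius in $Y_t$ costs $\beta^{-0.6}/\mathcal A_l$. For an angle, we use here that $r_l(t)=r_l$, since $t<\tau(k)$. When $\mathcal A_l=A_{i-1}$, Lemma 3.1(2) supplies an additional factor $\beta$.

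Hence, for $q=0,1,2$, the part of $f_{ij}$ with $|\nu|\ge q$ has quasi-norm, for the weight $Y_te^{2s\sum|\mathsf m|_l}$, at most
$$C^\Delta\beta^{0.6(q-1)}E_{ij}/A_i\le C^\Delta\,\Omega\,\beta^{3\Delta+0.6(q-1)}.\tag{5.6}$$
We now estimate the quasi-norm given by the square bracket in (5.5).

*Terms with $k\ne0$.* Here $\max(t,\overline t)=\overline t$. Since $g_j$ is absent, $\rho^{\overline t}\le C/(\Omega\beta^3)$. So (5.6) with $q=0$ gives the general bound $C^\Delta\beta^{3\Delta-3.6}$. We claim that in fact the bound $C^\Delta\beta^{0.4+\Delta}$ holds. For $\Delta\ge2$ this is already proved. For $\Delta=1$ there are three kinds of terms.

1. *Terms containing a mean anomaly.* Then $t<\tau(k)$ gives $\rho^t\le C/\mathsf n_j$. Hence $\rho^{-(T^--t)_+/4}\le C(\mu_j\beta^{-4.4})^{1/4}\le C\beta^{2.4}$, because $\mu_j\le\beta^{14}$. The bound is $C\beta^{1.8}$.
2. *Terms of the remainder in Lemma 3.1(3).* These gain $\beta^2$, and the bound is $C\beta^{1.4}$.
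3. *Terms of $Q_j$.* These occur only for $j\ge3$, and they contain no angle of planet $j$. If $\nu=0$, then $\rho^{\overline t}\le C/(\Omega\beta)$, and the bound is $C\beta^{3-0.6-1}$. If $\nu\ne0$, then $\rho^{\overline t}\le C/(\Omega\beta^{1.6})$, and (5.6) with $q=1$ gives $C\beta^{3-1.6}$.

This proves the claim. By (5.5),
$$|f_{ij}^{>t}|_t\le C^\Delta\beta^{0.4+0.96\Delta}\rho^{-\kappa|t-T_j|}.$$
For $t>T^+$ the left side vanishes.

*Terms with $k=0$ and $|\nu|\ge2$.* Let $l$ realize the maximum in $Y_t$. If $l$ is the pair $(\Psi_j,g_j)$, then $\mathcal A_l\ge cA_i/\beta$. So (5.6) improves by a factor $\beta$, while $\rho^{T^+}\le C/(\Omega\beta^4)$.

For every other $l$ we have $\rho^{T^+-\tau_l}\ge c/\beta$, and hence $G_l(T^+)\ge c\beta^{-1/2}$. Since $\rho^t/G_l(t)$ increases with $t$,
$$\rho^{\max(t,\overline t)}/G_l(t)\le C/(\Omega\beta^{3.5})\qquad(t\le T^+).$$
The factor $1/G_l(t)$ was not used in (5.6). In both cases, (5.6) with $q=2$ therefore gives $C^\Delta\beta^{3\Delta-2.9}$. By (5.5), these terms contribute at most
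$$C^\Delta\beta^{0.06\Delta}\rho^{-\kappa|t-T_j|}.$$
This bound extends to $t>T^+$, since each further step gains $\rho^{-\kappa}$, as observed before (5.4).

Finally, add the $\theta$-th powers over $\Delta\ge1$ and over $j$. The series in $\Delta$ converge for small $\beta$, and the $T_j$ are distinct. ∎

## Appendix A. Checking the non-degeneracy condition

We prove Proposition 3.2. Define an approximate frequency map $\bar\omega(\xi)$ as follows. Its component for $\Lambda_j$ is the Keplerian frequency. Its components for $H_j$ and $\Psi_j$, $j\ge2$, are the corresponding derivatives of $\bar f_j$. Its component for $\Psi_1$ is $\partial_{\Psi_1}\bar f_2$.

By Lemma 3.1, the derivative of the average of $f_{ij'}$ with respect to $I_l$ is at most $C^{j'-i}E_{ij'}/\max(A_i,\mathcal A_l)$. If $l$ belongs to planet $j$, it vanishes unless $i-1\le j\le j'$. For $j\ge2$,
$$E_{ij'}\le C^{|i-j|+|j'-j|}\,\beta^{4(j-1-i)+6(j'-j)}E_{j-1,j}.$$
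So the terms with $(i,j')\ne(j-1,j)$ add up to $O(\beta^2\Omega_l)$. The same comparison with $E_{12}$ applies to planet 1. With Lemma 3.1(4), this gives
$$\omega_l^0-\bar\omega_l=O(\beta\Omega_l).\tag{A.1}$$

Each function $\bar\omega_l/\Omega_l$ depends on boundedly many coordinates of $\xi$ and has uniformly bounded $C^2$ norm. We show that the Jacobian of this normalized map at $\xi^*$ has an inverse bounded in the sup norm, uniformly in $n$.

The Keplerian frequencies $(\Lambda_j/A_j)^{-3}$ determine the variations of $\Lambda_j/A_j$. We may then move these variations to the right-hand side.

The frequencies of $\Psi_1,H_2,\Psi_2$ are, up to a linear map with bounded inverse, the gradient of $\mathsf x_2^{-3}\mathcal W(u,v)$. By (3.4), the Hessian determinant of this function at $u=v=0$ is
$$12^3\,\mathsf x_2^{-11}\det\begin{pmatrix}-1&-4&-3\\-4&1&3\\-3&3&4\end{pmatrix}=4\cdot12^3\,\mathsf x_2^{-11}\ne0 .$$
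For small $u^*,v^*$, this determines the variations of $u,v,\mathsf x_2$.

For $j\ge3$, put $B=5-3\mathsf x_{j-1}^2$. Up to factors of modulus $\asymp1$ that depend only on the $\Lambda$'s, the normalized frequencies of $H_j$ and $\Psi_j$ are
$$\frac{B\,\mathsf c_j}{\mathsf x_{j-1}\mathsf x_j^3},\qquad\frac{B(3\mathsf c_j^2-1)}{\mathsf x_j^4}.$$
Use the first to eliminate $\mathsf c_j$. At a fixed value of the first, the differential of the second is
$$\frac B{\mathsf x_j^4}\Big[(6\mathsf c_j^2+4)\frac{d\mathsf x_j}{\mathsf x_j}+\Big(6\mathsf c_j^2+(3\mathsf c_j^2+1)\frac{6\mathsf x_{j-1}^2}B\Big)\frac{d\mathsf x_{j-1}}{\mathsf x_{j-1}}\Big].$$
The second coefficient is smaller than the first exactly when $\mathsf x_{j-1}^2(1+\mathsf c_j^2)<10/9$. By (1.2), their ratio at $\xi^*$ is at most $1-c$. So the recursion for $d\mathsf x_j/\mathsf x_j$ is a uniform contraction, and the inverse Jacobian is bounded.

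By the inverse function theorem in the sup norm, $\bar\omega$ has a continuous inverse with values in $\mathcal X$, defined on $|\omega'_l-\omega_l^*|\le2\eta\Omega_l$. Here $\omega^*=\bar\omega(\xi^*)$, and $\eta$ depends only on $\delta$. By (A.1), we may take
$$\mathcal T_0(\xi,\omega')=\bar\omega^{-1}\big(\omega'-\omega^0(\xi)+\bar\omega(\xi)\big).\qquad∎$$

## Appendix B. From frequencies to phase space

Here $n$ is fixed, and constants may depend on all the data. Let $\mathcal G'\subset\mathcal G$ be a compact set of positive measure consisting of rationally independent vectors.

Consider all invariant Lagrangian tori $(V(\varphi),\varphi+U(\varphi))$ of $\mathrm H$ that have frequency in $\mathcal G'$ and satisfy the bounds of Theorem 4.2 for some $\xi\in\mathcal X$. From now on $V$ includes the actions at $\xi$. By Montel's theorem this family is compact, so its union $\mathcal K$ is compact. By Cauchy's estimate, $\|DU\|\le1/2$ on the real torus. Thus each torus is a graph over the angles.

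Near one such torus, with frequency $\omega$, the map
$$(J,\varphi)\mapsto\big(V(\varphi)+(1+DU)^{-\mathsf T}J,\ \varphi+U(\varphi)\big)$$
is canonical, because the torus is Lagrangian. It turns $\mathrm H$ into $\text{const}+\omega\cdot J+O(|J|^2)$, uniformly over the family.

Suppose that a point of another torus, with frequency $\omega'$, lies within a small distance $\varrho>0$ of this one. Since $\dot J=O(|J|^2)$, its orbit satisfies $|J|\le C\varrho$ for a time $T=c/\varrho$. During this time its angles advance by $\omega T+O(1)$. They also advance by $\omega'T+O(1)$. Hence $|\omega-\omega'|\le C\varrho$.

The frequency is therefore a well-defined Lipschitz function on $\mathcal K$. It maps each slice of $\mathcal K$ at fixed angles onto $\mathcal G'$. Each slice consequently has measure at least $c\operatorname{meas}\mathcal G'$, and Fubini's theorem gives $\operatorname{meas}\mathcal K>0$. ∎
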